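\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title{Bergman-Einstein metrics on Stein spaces: the Huang-Xiao conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a normal Stein space of dimension $n\ge2$ with compact, smooth, strongly pseudoconvex boundary is biholomorphic to the unit ball if its Bergman metric is K\"ahler-Einstein. This settles the Huang-Xiao generalization of Cheng's conjecture, which for singular spaces was known when the boundary is algebraic. The same conclusion holds if the Bergman metric has constant scalar curvature or is merely extremal.
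\end{abstract}
\maketitle

\section{Introduction}

A smoothly bounded strongly pseudoconvex domain in $\C^n$ carries two canonical complete K\"ahler metrics: the Bergman metric, and the K\"ahler-Einstein metric of Cheng and Yau \cite{CY}. Cheng \cite{Cheng} conjectured that they agree only when the domain is biholomorphic to the unit ball $\B^n$. This was proved by Fu-Wong \cite{FW} and Nemirovski-Shafikov \cite{NS} for $n=2$, and by Huang-Xiao \cite{HX} in higher dimensions. Huang-Li \cite{HL} extended it to Stein manifolds. Kobayashi's definition of the Bergman metric \cite{Ko} also makes sense on the regular part of a singular space, and Huang and Xiao proposed the following.

\begin{conjecture}[\cite{HX2}]\label{conj}
Among normal Stein spaces with compact, smooth, strongly pseudoconvex boundary, the unit ball is the only one whose Bergman metric is K\"ahler-Einstein on the regular part.
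\end{conjecture}

Huang and Li \cite[Theorem 1.1]{HL} proved that the Einstein condition forces the boundary to be \emph{spherical}, that is, locally CR equivalent to the sphere. If the boundary is also CR equivalent to an algebraic CR manifold, a theorem of Huang \cite{Hu} then shows that the space is a quotient $\B^n/\Gamma$ by a finite fixed point free group. Nontrivial quotients were excluded by Ebenfelt-Xiao-Xu \cite{EXX} for abelian $\Gamma$, by Ganguly-Sinha \cite{GS} for $n=2$, and recently by Ganguly-Sahi \cite{GSa} in general. Thus Conjecture \ref{conj} was known for algebraic boundaries. We prove it without this hypothesis.

\begin{theorem}\label{thm:main}
Let $\Omega$ be a normal Stein space of dimension $n\ge 2$ with compact, smooth, strongly pseudoconvex boundary. Its Bergman metric is K\"ahler-Einstein on $\Reg\Omega$ if and only if $\Omega$ is biholomorphic to $\B^n$.
\end{theorem}

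By the sphericity theorem of Huang and Li, Theorem \ref{thm:main} follows from the next result.

\begin{theorem}\label{thm:sph}
Let $\Omega$ be as in Theorem \ref{thm:main}. If $\partial\Omega$ is spherical and the Bergman metric has constant scalar curvature, then $\Omega$ is biholomorphic to $\B^n$.
\end{theorem}

A spherical boundary alone does not make $\Omega$ a finite ball quotient. For example, one may contract the zero section of the unit disk bundle in the anticanonical bundle of a compact quotient of $\B^{n-1}$. So we cannot start from a formula for the Bergman kernel as a finite sum, as \cite{EXX,GS,GSa} do. Instead we continue the kernel meromorphically across the boundary. Its poles lie along the images of complex hyperplane sections of the ball. We show that such an image must cross itself unless the boundary is covered by the sphere. A crossing of this kind is incompatible with the Einstein equation. This last local obstruction is the one that Ganguly and Sahi \cite{GSa} found for finite groups, adapted here to arbitrary automorphisms. The new steps are the continuation of the kernel and the construction of the crossing.

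A K\"ahler metric is \emph{extremal} if the $(1,0)$-gradient of its scalar curvature is holomorphic. For domains in $\C^n$, Bergman metrics that are extremal or have constant scalar curvature were studied in \cite{Sha,HL2,LL,EG}. Combining the boundary analysis of those papers with Theorem \ref{thm:sph}, we obtain a stronger form of the conjecture.

\begin{theorem}\label{thm:ext}
Let $\Omega$ be as in Theorem \ref{thm:main}. If its Bergman metric is extremal, in particular if it has constant scalar curvature, then $\Omega$ is biholomorphic to $\B^n$.
\end{theorem}

Normality cannot be dropped, since gluing two points of $\B^n$ does not change the Bergman metric. We do not treat weakly pseudoconvex boundaries, for which see \cite{SX,HHL}.

Section \ref{sec:prelim} fixes notation and collects background. In Section \ref{sec:pole} we derive the local obstruction. In Section \ref{sec:cont} we continue the Bergman kernel and rule out crossings, and in Section \ref{sec:caps} we construct them. Section \ref{sec:finite} treats finite ball quotients and completes the proofs of Theorems \ref{thm:main} and \ref{thm:sph}. Theorem \ref{thm:ext} is proved in Section \ref{sec:ext}.

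\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$, $\B=\B^n$, $S=\partial\B$, $\ip{\zeta}{z}=\sum\zeta_j\bar z_j$ and $d\zeta=d\zeta_1\wedge\dots\wedge d\zeta_n$.

\subsection{The Bergman metric}
The space $\Omega$ is connected. As in \cite[Section 1]{HL}, we regard $\overline\Omega$ as a compact subset of a closed analytic set $\Omega'\subset\C^N$ that is smooth along $\partial\Omega$. After shrinking and re-embedding $\Omega'$, we have $\Omega=\{\rho<0\}$, where $\rho$ is continuous and plurisubharmonic on $\Omega'$ and is a smooth defining function near $\partial\Omega$. The set $\Sing\Omega$ is finite and $\Reg\Omega$ is connected.

Let $A^2(\Omega)$ be the space of square integrable holomorphic $n$-forms on $\Reg\Omega$. We normalize the inner product so that, in coordinates,
\[
(F\,d\zeta,F'd\zeta)=\int F\overline{F'}\,d\nu,
\]
where $\nu$ is Lebesgue measure times $n!/\pi^n$. If $F_j\,d\zeta$ are the local expressions of an orthonormal basis, the Bergman kernel is $K(\zeta,\bar z)=\sum F_j(\zeta)\overline{F_j(z)}$. For the ball it is
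\[
k_z(\zeta)=(1-\ip{\zeta}{z})^{-(n+1)}.
\]
The Bergman metric is $g=(\partial_i\partial_{\bar j}\log K(\zeta,\bar\zeta))$. Its scalar curvature is
\begin{equation}\label{eq:scal}
\Scal=-n-\Delta u,\qquad\text{where}\quad u=\log\frac{\det g}{(n+1)^nK},\quad \Delta u=\tr(g^{-1}\partial\db u).
\end{equation}
Replacing $\bar\zeta$ by an independent variable $\xi$, we use the same formulas for meromorphic functions $K(\zeta,\xi)$. Since $\Scal$ is a rational expression in the derivatives of $K$, the property of having constant scalar curvature persists under meromorphic continuation.

\subsection{Automorphisms of the ball}
Let $G=\mathrm{Aut}(\B)$. We represent $\gamma\in G$ by a matrix in $SU(n,1)$ acting on $Z=(1,\zeta)$. Put $\Xi=(1,-\xi)$. Using the bilinear dot product, define
\[
\ell_\gamma(\zeta,\xi)=\Xi\cdot\gamma Z,\qquad \ell=\ell_I=1-\zeta\cdot\xi .
\]
The Jacobian determinant of $\gamma$ is $(\gamma Z)_0^{-(n+1)}$. Hence
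\begin{equation}\label{eq:pull}
\gamma^*(k_z\,d\zeta)=\ell_\gamma(\zeta,\bar z)^{-(n+1)}d\zeta .
\end{equation}
We call $\gamma$ \emph{quadratic} if the minimal polynomial of its matrix has degree at most two.

\subsection{Caps and CR immersions}
For $a\in S$ and $-1\le t<1$, the \emph{cap} $C=C(a,t)$ and the \emph{solid cap} $\widehat C$ are
\[
C=\{\zeta\in S:\re\ip{\zeta}{a}>t\},\qquad \widehat C=\{\zeta\in\overline\B:\re\ip{\zeta}{a}>t\}.
\]
Caps are the open balls of the round metric, including complements of points. The intersection of two caps is connected.

Let $M$ be a spherical CR manifold of dimension $2n-1$. A \emph{CR immersion} into $M$ is a smooth CR map from an open subset of $S$ to $M$ that is a local diffeomorphism. A CR immersion of a connected set into $S$ is the restriction of an element of $G$ \cite{Al,CM}. This has two consequences. First, two CR immersions of a connected set into $M$ that agree near one point agree everywhere. Second, if $f$ is a CR immersion and $f(\zeta_0)=f(\zeta_1)$, there is a unique $\gamma\in G$ with $\gamma\zeta_0=\zeta_1$ and $f\circ\gamma=f$ near $\zeta_0$. We call $\gamma$ the \emph{transition} from $\zeta_0$ to $\zeta_1$.

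\begin{lemma}\label{lem:fill}
A CR immersion $f:C\to\partial\Omega$ extends to a smooth map $f:\widehat C\to\overline\Omega$ that is holomorphic on $\widehat C\cap\B$ and sends this set into $\Omega$. At points of $C$ it is a local diffeomorphism of manifolds with boundary.

Let $X$ be the set of points of $\widehat C\cap\B$ at which $f$ is not a local biholomorphism to $\Reg\Omega$. On any compact subset of $\widehat C$, the set $X$ is finite and the fibers of $f$ have bounded cardinality. The same holds with $S,\overline\B$ in place of $C,\widehat C$.
\end{lemma}

\begin{proof}
Smooth CR functions on a cap extend holomorphically to the solid cap, smoothly up to $C$. This is a case of the Lewy-Hartogs extension theorem; see \cite[Theorem 1]{Lu}. So $f$ extends as a map to $\C^N$.

Every point of $\widehat C\cap\B$ lies on a slice $\{\ip{\zeta}{a}=\text{const}\}$ whose boundary is in $C$. By the maximum principle, $f$ takes values in $\Omega'$ and $\rho\circ f\le0$. At points of $C$, the differential $df$ is complex linear and maps $TS$ onto $T\partial\Omega$. It is therefore an isomorphism onto $T\Omega'$, and $f$ is a local diffeomorphism there. In particular $\rho\circ f\not\equiv0$, so $\rho\circ f<0$ in the interior.

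The set $X$ is analytic and does not accumulate on $C$. Hence $\re\ip{\zeta}{a}$ attains a maximum on each irreducible component of $X$. Thus $\ip{\zeta}{a}$ is constant on that component, which is then compact, and so is a point. It follows that $X$ is finite on compact sets and that $f$ has discrete fibers. A holomorphic map with discrete fibers has locally bounded multiplicity. The proof for $S$ is the same.
\end{proof}

\section{The K\"ahler-Einstein equation along a pole}\label{sec:pole}

In this section we obtain a necessary condition on the poles of a kernel of constant scalar curvature. The arguments follow \cite[Sections 3 and 4]{GSa}, where finite unitary groups and the Einstein equation are treated. Let $E_\zeta=\sum\zeta_j\partial_{\zeta_j}$ and $E_\xi=\sum\xi_j\partial_{\xi_j}$, and put
\[
\Box_m=\sum_{j=1}^n\partial_{\zeta_j}\partial_{\xi_j}-(E_\zeta+m)(E_\xi+m),\qquad \Box=\Box_{n+1}.
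\]
Here $O(\ell^m)$ denotes a holomorphic function divisible by $\ell^m$.

\begin{lemma}\label{lem:box}
Let $K=\ell^{-(n+1)}+\varphi$, where $\varphi$ is holomorphic near a point of $\{\ell=0\}$. If $K$ has constant scalar curvature, then $\det g=(n+1)^nK$, and $\Box\varphi=0$ on $\{\ell=0\}$.
\end{lemma}

\begin{proof}
Let $g_0$ be the metric of $\ell^{-(n+1)}$. It has determinant $(n+1)^n\ell^{-(n+1)}$, and its inverse has entries $\ell(\delta_{ij}-\xi_i\zeta_j)/(n+1)$. For a holomorphic function $w$, the matrix $A(w)=g_0^{-1}(\partial_{\zeta_i}\partial_{\xi_j}w)$ thus has entries
\[
A(w)_{ij}=\frac{\ell}{n+1}\,(\partial_{\zeta_i}-\xi_iE_\zeta)\,\partial_{\xi_j}w .
\]
Since $(\partial_{\zeta_i}-\xi_iE_\zeta)\ell=-\xi_i\ell$, we have $A(w)=O(\ell^m)$ whenever $w=O(\ell^m)$ with $m\ge1$. The product rule gives
\begin{equation}\label{eq:ind}
(n+1)\tr A(\ell^mh)=m(m-n)\,\ell^mh+\ell^{m+1}\Box_mh .
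\end{equation}

Put $v=\log(1+\ell^{n+1}\varphi)=\ell^{n+1}\varphi+O(\ell^{2n+2})$. Then $g=g_0(I+A(v))$. By \eqref{eq:ind} with $m=n+1$,
\begin{equation}\label{eq:u}
u=\log\det(I+A(v))-v=\frac{\ell^{n+2}}{n+1}\,\Box\varphi+O(\ell^{2n+2}).
\end{equation}
Suppose that $u\not\equiv0$. Write $u=\ell^mh$, where $m\ge n+2$ and $h$ is not divisible by $\ell$. Then
\[
\Delta u=\tr\big((I+A(v))^{-1}A(u)\big)=\frac{m(m-n)}{n+1}\,\ell^mh+O(\ell^{m+1}).
\]
This function vanishes on $\{\ell=0\}$ but not identically, so $\Scal$ is not constant. Hence $u\equiv0$, and \eqref{eq:u} gives $\Box\varphi=O(\ell^n)$.
\end{proof}

\begin{remark}
For the kernel of $\B^2/\Gamma$, the value of $\Box\varphi$ at $\zeta=\xi=(1,0)$ is three times the quantity $C(\Gamma)$ of \cite{GS}.
\end{remark}

\begin{proposition}\label{prop:local}
Let $\gamma_0=I,\ \gamma_1=\gamma,\ \gamma_2,\dots,\gamma_m$ be distinct elements of $G$, with $\gamma$ not quadratic. Let $O\subset\C^n\times\C^n$ be a connected open set. Suppose that $O$ contains a point at which $\ell=\ell_\gamma=0$ and $Z,\gamma Z$ are linearly independent. If $h$ is holomorphic on $O$, then
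\[
K=\sum_{j=0}^m\ell_{\gamma_j}^{-(n+1)}+h
\]
does not have constant scalar curvature.
\end{proposition}

\begin{proof}
None of the matrices $\gamma^2,\gamma_2,\dots,\gamma_m$ lies in the span of $I$ and $\gamma$. For $\gamma^2$ this is the hypothesis. If $\gamma_j=\alpha I+\beta\gamma$ with $j\ge2$, then $\alpha\beta\ne0$, because the automorphisms are distinct. Taking adjoints for the Hermitian form gives $(\bar\alpha I+\bar\beta\gamma^{-1})(\alpha I+\beta\gamma)=I$, which makes $\gamma$ quadratic.

By Lemma \ref{lem:dep} below, for generic $\zeta$ none of the vectors $\gamma^2Z,\gamma_2Z,\dots,\gamma_mZ$ lies in the plane spanned by $Z$ and $\gamma Z$. Move the given point slightly, keeping $\ell=\ell_\gamma=0$, so that $\zeta$ is generic. Then move $\Xi$ slightly within the annihilator of that plane. We obtain a point $P\in O$ at which
\[
\ell=\ell_\gamma=0,\qquad \ell_{\gamma^2}\neq0,\qquad \ell_{\gamma_j}\ne0\quad(j\ge2).
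\]

On functions that are homogeneous of degree $-(n+1)$ in each of $Z$ and $\Xi$, Euler's identity gives $\Box=-\sum_{i=0}^n\partial_{Z_i}\partial_{\Xi_i}$. Therefore
\[
\Box\,\ell_\gamma^{-(n+1)}=-(n+1)(n+2)\frac{\ell_{\gamma^2}}{\ell_\gamma^{n+3}}+(n+1)\frac{\tr\gamma}{\ell_\gamma^{n+2}} .
\]
Put $\varphi=K-\ell^{-(n+1)}$. Then $\ell_\gamma^{n+3}\Box\varphi$ is holomorphic near $P$ and nonzero at $P$. If the scalar curvature were constant, Lemma \ref{lem:box} would make this function vanish on $\{\ell=0,\ \ell_\gamma\ne0\}$ near $P$. This set has $P$ in its closure, since $Z$ and $\gamma Z$ are independent. We have a contradiction.
\end{proof}

\begin{lemma}\label{lem:dep}
Let $\gamma$ be non-quadratic. If $T$ is a matrix such that $Z,\gamma Z,TZ$ are linearly dependent for all $Z\in\C^{n+1}$, then $T$ lies in the span of $I$ and $\gamma$.
\end{lemma}

\begin{proof}
A matrix of rank at most one satisfies a quadratic equation. Hence every eigenspace of $\gamma$ has codimension at least two. Off the eigenspaces we have $TZ=\alpha(Z)Z+\beta(Z)\gamma Z$, where $\alpha$ and $\beta$ are holomorphic and homogeneous of degree zero. They extend to entire functions, so they are constant.
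\end{proof}

\section{Continuation of the Bergman kernel}\label{sec:cont}

Let $f:C\to M$ be a CR immersion of a cap. A \emph{crossing} of $f$ consists of a complex affine hyperplane $H\subset\C^n\setminus\{0\}$ and distinct points $\zeta_0,\zeta_1\in H\cap S$ such that:
\begin{enumerate}
\item $H\cap\overline\B\subset\widehat C$;
\item $f(\zeta_0)=f(\zeta_1)$;
\item the transition from $\zeta_0$ to $\zeta_1$ is not quadratic.
\end{enumerate}

\begin{proposition}\label{prop:nocross}
If $\partial\Omega$ is spherical and the Bergman metric of $\Omega$ has constant scalar curvature, then no CR immersion of a cap into $\partial\Omega$ has a crossing.
\end{proposition}

We first set up notation. Suppose that $f:C(a,t)\to\partial\Omega$ has a crossing, and extend $f$ by Lemma \ref{lem:fill}. Write $H=\{\zeta:\ip{\zeta}{z_0}=1\}$, so that $|z_0|>1$. Choose $t<t_1<t_2<1$, with corresponding solid caps $U_1\supset U_2$ centered at $a$, such that $H\cap\overline\B\subset U_2$ and $\overline{U_1}\setminus U_2$ contains no point of $X$. Let $\chi$ be a smooth real function on $\overline\B$ that is supported in $U_1$ and equals $1$ on $U_2$. Put
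\[
Q=\overline\B\setminus U_2,\qquad W=\{z\in\C^n\setminus Q:\ \ip{\zeta}{z}\ne1\text{ for all }\zeta\in Q\}.
\]
The set $Q$ is compact and convex. The set $W$ is open and contains $z_0$, and $W\cap\overline\B=U_2$.

The set $W$ is also connected. Indeed, let $z\in W$ with $|z|>1$. Separate $1$ from the convex set $\ip{Q}{z}\subset\C$ by a real line. This lets us write $z=e/\bar\mu$, with $e\in S$, $0<|\mu|<1$ and $\re\ip{\zeta}{e}<\re\mu$ on $Q$. Join $\mu$ to $1$ by a path in $\{\mu':0<|\mu'|\le1,\ \re\mu'\ge\re\mu\}$. The points $e/\bar\mu'$ then join $z$ to $e\in U_2$ within $W$.

Let $Y$ be $\Omega$ minus the finite set $\Sing\Omega\cup f(X\cap\supp\chi)$. Holomorphic forms on $Y$ extend to $\Reg\Omega$. For a form $\theta$ supported in $\supp\chi$, let $f_*\theta$ be the form on $Y$ obtained by summing $\theta$ over the local inverses of $f$. This operation commutes with $\db$. By Lemma \ref{lem:fill}, it is bounded on square integrable $(n,0)$-forms.

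For $\alpha\in A^2(\Omega)$, write $f^*\alpha=F_\alpha\,d\zeta$. The function $F_\alpha$ extends holomorphically across the discrete set $X$, and $\|F_\alpha\|_{L^2(U_1)}\le c\|\alpha\|$. For $z\in U_2\cap\B$, define $\mathcal K_z\in A^2(\Omega)$ by $(\alpha,\mathcal K_z)=F_\alpha(z)$. Then $f^*\mathcal K_z=K(\zeta,\bar z)\,d\zeta$, where $K$ is the Bergman kernel of $\Omega$ in the coordinate $\zeta$.

\begin{lemma}\label{lem:cont}
There is an antiholomorphic map $z\mapsto\theta_z$ from $W$ to the square integrable $(n,0)$-forms on $Y$ such that
\begin{align}
\db\theta_z&=-f_*(k_z\,\db\chi\wedge d\zeta)&&\text{for }z\in W,\label{eq:dbar}\\
\mathcal K_z&=f_*(\chi k_z\,d\zeta)+\theta_z&&\text{for }z\in U_2\cap\B.\label{eq:dec}
\end{align}
\end{lemma}

\begin{proof}
For a holomorphic polynomial $F$ and $z\in W$, put
\[
\Lambda_z(F)=\int_\B(1-\chi)F\,\overline{k_z}\,d\nu .
\]
This is holomorphic in $z$, because $1-\chi$ is supported in $Q$. By the reproducing property of $k_z$,
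\begin{equation}\label{eq:repro}
F(z)=\int_\B\chi F\,\overline{k_z}\,d\nu+\Lambda_z(F)\qquad\text{for }z\in U_2\cap\B .
\end{equation}
We claim that $|\Lambda_z(F)|\le c\|F\|_{L^2(U_1)}$, locally uniformly in $z\in W$.

For a map $\sigma$ of the variable $\zeta$ with values in $\C^n$, consider the Cauchy-Fantappi\`e form
\[
\eta(\sigma)=\sum_j(-1)^{j-1}\sigma_j\bigwedge_{i\ne j}d\sigma_i\wedge d\zeta .
\]
We use the two maps
\[
\sigma'=\frac{\bar\zeta}{1-\ip{z}{\zeta}},\qquad
\sigma''=\frac{(1-\ip{\zeta}{z})\bar\zeta-(1-|\zeta|^2)\bar z}{|1-\ip{\zeta}{z}|^2-(1-|\zeta|^2)(1-|z|^2)} .
\]
The second is familiar from explicit solutions of the $\db$-equation in the ball \cite{Char}. Both are smooth for $(\zeta,z)\in Q\times W$. Indeed, if $|z|\ge1$ the second denominator is at least $|1-\ip{\zeta}{z}|^2>0$, and if $|z|<1$ it vanishes on $\overline\B$ only at $\zeta=z$.

Direct calculation gives $d\eta(\sigma')=n\,\overline{k_z}\,d\bar\zeta\wedge d\zeta$ and $\sigma''\cdot(\zeta-z)=1$. The last identity implies $d\eta(\sigma'')=0$. Moreover $\sigma'=\sigma''$ on $S$, so the two forms have the same pullback to $S$. Stokes' theorem, applied to $(1-\chi)F\,(\eta(\sigma')-\eta(\sigma''))$, now gives
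\[
\Lambda_z(F)=c_n\int_\B F\,d\chi\wedge\big(\eta(\sigma')-\eta(\sigma'')\big)
\]
for a constant $c_n$. This proves the claim.

Since $U_1\cap\B$ is bounded and convex, polynomials are dense in its Bergman space. So $\Lambda_z$ extends to a holomorphic family of bounded functionals on that space, and \eqref{eq:repro} remains true. Define $\lambda_z\in A^2(\Omega)$ by $(\alpha,\lambda_z)=\Lambda_z(F_\alpha)$. It is antiholomorphic in $z\in W$. If $\Pi$ is the orthogonal projection onto $A^2(\Omega)$, then \eqref{eq:repro} says that
\begin{equation}\label{eq:proj}
\mathcal K_z=\Pi f_*(\chi k_z\,d\zeta)+\lambda_z\qquad\text{for }z\in U_2\cap\B.
\end{equation}

It remains to remove $\Pi$. We use Demailly's $L^2$ theorem \cite[Th\'eor\`eme 4.1]{De}. Suppose that a manifold admits some complete K\"ahler metric, and that $\omega=i\partial\db\psi$ is a K\"ahler form on it. Then every $\db$-closed $(n,1)$-form $\beta$ of finite norm equals $\db\theta$ for some $\theta$ with $\|\theta\|\le\|\beta\|$, where the norms are taken with respect to $\omega$ and the weight $e^{-\psi}$.

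The manifold $Y$ admits a complete K\"ahler metric, since it embeds as a closed submanifold of the complement of a finite set in a Euclidean space. Take for $\psi$ the squared norm of $\C^N$, which is bounded on $Y$. We obtain a bounded linear operator $T$ on closed square integrable $(n,1)$-forms such that $\db T\beta=\beta$ and $T\beta\perp A^2(\Omega)$.

Put $\beta_z=f_*(k_z\,\db\chi\wedge d\zeta)$. The support of $d\chi$ is a compact subset of $Q$ on which $f$ is a local diffeomorphism. Hence, for $z\in W$, the forms $\beta_z$ are closed, square integrable and antiholomorphic in $z$. For $z\in U_2\cap\B$ we have
\[
\Pi f_*(\chi k_z\,d\zeta)=f_*(\chi k_z\,d\zeta)-T\beta_z .
\]
By \eqref{eq:proj}, the form $\theta_z=\lambda_z-T\beta_z$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nocross}]
Let $D=U_2\cap f^{-1}(Y)$. This is the complement of a discrete set in $U_2\cap\B$, so it is connected. Use \eqref{eq:dec} to define $\mathcal K_z$ for all $z\in W$, and write $f^*\mathcal K_z=K(\zeta,\bar z)\,d\zeta$ on $D$. We check that $K$ is meromorphic in $(\zeta,\bar z)$ on $D\times W$.

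Fix $(\zeta^*,z^*)\in D\times W$. Let $\psi_j$ be the branches of $f^{-1}\circ f$ that send $\zeta^*$ to the finitely many points of $\supp\chi$ over $f(\zeta^*)$. Near $(\zeta^*,z^*)$ we have
\begin{equation}\label{eq:branches}
K(\zeta,\bar z)\,d\zeta=\sum_j\psi_j^*(\chi k_z\,d\zeta)+f^*\theta_z .
\end{equation}
If $\ip{\psi_j(\zeta^*)}{z^*}=1$, then $\psi_j(\zeta^*)\in U_2$, where $\chi=1$. So the $j$-th term is meromorphic. The other terms of the sum are smooth. By \eqref{eq:dbar}, their sum with $f^*\theta_z$ is $\db$-closed in $\zeta$. It is also antiholomorphic in $z$ with values in $L^2_{\rm loc}$, so it is holomorphic in $(\zeta,\bar z)$.

Thus $K$ is a meromorphic continuation of the Bergman kernel to the connected set $D\times W$. Consequently it has constant scalar curvature there.

Now apply the same reasoning with $(\zeta^*,z^*)=(\zeta_0,z_0)$. The points of $\supp\chi$ over $f(\zeta_0)$ all lie on $S$. The corresponding branches are transitions, so they belong to $G$. Let $\gamma_0=I,\ \gamma_1=\gamma,\ \gamma_2,\dots,\gamma_m$ be those that send $\zeta_0$ into $H$, with $\gamma\zeta_0=\zeta_1$. By \eqref{eq:pull} and \eqref{eq:branches}, there are small balls $N\ni\zeta_0$ and $N'\ni\bar z_0$ such that
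\[
K=\sum_{j=0}^m\ell_{\gamma_j}^{-(n+1)}+h\qquad\text{on }O=(N\cap\B)\times N',
\]
with $h$ holomorphic.

At $(\zeta_0,\bar z_0)$ we have $\ell=\ell_\gamma=0$, and $Z,\gamma Z$ are independent because $\zeta_0\ne\zeta_1$. So for $\zeta\in\B$ close to $\zeta_0$, the linear equations $\ell=\ell_\gamma=0$ have a solution $\xi$ close to $\bar z_0$. Hence $O$ contains a point of the kind required in Proposition \ref{prop:local}, and we have a contradiction.
\end{proof}

\section{Maximal caps in a spherical CR manifold}\label{sec:caps}

This section concerns only the boundary. We enlarge a cap until the CR immersion can no longer be continued, and then use compactness. The use of maximal balls and recurrence goes back to Fried \cite{Fr}, Miner \cite{Mi} and Kulkarni-Pinkall \cite{KP}.

\begin{proposition}\label{prop:cross}
Let $M$ be a compact connected spherical CR manifold of dimension $2n-1\ge3$. Then either there is a CR immersion $S\to M$, or some CR immersion of a cap into $M$ has a crossing.
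\end{proposition}

We first treat caps that omit a single point.

\begin{lemma}\label{lem:entire}
The proposition holds if there is a CR immersion $f:S\setminus\{b\}\to M$.
\end{lemma}

\begin{proof}
We may assume that $f$ does not extend to a CR immersion of $S$. Let $\kappa:V\to M$ be a CR immersion of a connected open set, and suppose that $f=\kappa\circ\tau$ near some point, with $\tau\in G$. This identity then holds on the connected set $\tau^{-1}V\setminus\{b\}$. So $\tau b\notin V$, since otherwise $f$ would extend.

We use this twice. Taking for $\kappa$ an injective chart around a limit point of the image of $f$, we see that the image is closed. Hence $f$ is onto. Taking $\kappa=f$, we see that every transition $\gamma$ fixes $b$ and satisfies $f\circ\gamma=f$ on $S\setminus\{b\}$. If $\gamma\ne I$, it has no other fixed point in $S$, because $f$ is locally injective.

As $f$ is open and $M$ is compact, there is a compact set $P\subset S\setminus\{b\}$ with $f(P)=M$. Choose $\zeta_0\in S\setminus\{b\}$ on a complex line through $b$ that is so nearly tangent to $S$ that it misses $P$. Choose $\zeta_1\in P$ with $f(\zeta_1)=f(\zeta_0)$. Then $\zeta_0\ne\zeta_1$, and the complex line $L$ through these points misses $b$.

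Suppose that the transition $\gamma$ from $\zeta_0$ to $\zeta_1$ is quadratic. Then it preserves the closed disk $L\cap\overline\B$ and has a fixed point there. This point must lie in $\B$. So $\gamma$ fixes the hyperbolic geodesic through that point and $b$, and hence fixes its other endpoint. This is impossible, so $\gamma$ is not quadratic.

Finally, choose a hyperplane $H\supset L$ that misses $b$. After composing $f$ with an automorphism fixing $b$, we may assume that $0\notin H$. We have found a crossing.
\end{proof}

\emph{For the rest of this section we assume that no CR immersion into $M$ is defined on the complement of a point.}

Let $f:C\to M$ be a CR immersion of a cap. Call $q\in\partial C$ \emph{singular} if no CR immersion of a cap centered at $q$ agrees with $f$ on the intersection of the two caps.

\begin{lemma}\label{lem:nonchar}
There is a CR immersion $f:C(a,t)\to M$ with a singular point $q\notin\C a$.
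\end{lemma}

\begin{proof}
Choose a CR immersion $f_0$ of a small cap centered at $e_1$. Let $V$ be the concentric cap with one quarter of the radius. For $a\in V$, let $C_a=C(a,t(a))$ be the largest cap centered at $a$ to which the germ of $f_0$ at $a$ extends as a CR immersion $f_a$. Then $-1<t(a)<1$. Also $V\subset C_a$, and $f_a=f_0$ on $V$. Hence $f_a=f_{a'}$ on $C_a\cap C_{a'}$ for all $a,a'\in V$.

Each $f_a$ has a singular point. Otherwise there are extensions to small caps $C_q'$ centered at all points $q\in\partial C_a$. Shrink each of these caps to one third of its radius. If two of the shrunken caps meet, then $C'_q\cap C'_{q'}$ contains $q$ or $q'$. It therefore meets $C_a$, and the two extensions agree on it. So $f_a$ extends to a neighborhood of $\overline{C_a}$, contrary to maximality.

Suppose that, for every $a\in V$, the map $f_a$ has a singular point $q=\mu(a)a$ in $\C a$. Then $|\mu(a)|=1$ and $\re\mu(a)=t(a)$. The point $q$ cannot lie in any $C_{a'}$, so
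\begin{equation}\label{eq:support}
t(a')\ge\re\big(\mu(a)\ip{a}{a'}\big)\qquad\text{for all }a,a'\in V .
\end{equation}
If $\ip{a}{a'}=\cos s$ is real, then \eqref{eq:support} and its symmetric version give $|t(a)-t(a')|\le1-\cos s$. All pairs of points on the great circle arc from $a$ to $a'$ also have real inner product. Subdividing the arc, we conclude that $t(a)=t(a')$.

For small $s$, put $\vartheta=\mp\arctan(\tan^2s)$ and consider the points
\[
e_1,\qquad (\cos s)e_1+(\sin s)e_2,\qquad e^{i\vartheta}\big((\cos s)e_1\pm i(\sin s)e_2\big),\qquad e^{i\vartheta}e_1 .
\]
Consecutive points have real inner product. Hence $t(e^{i\vartheta}e_1)=t(e_1)$ for all small $\vartheta$ of either sign. Now \eqref{eq:support} gives $\re\mu(e_1)\ge\re(\mu(e_1)e^{-i\vartheta})$ for these $\vartheta$. This forces $\mu(e_1)=1$, contradicting $t(e_1)<1$.
\end{proof}

Fix $f$, $C=C(a,t)$ and $q$ as in Lemma \ref{lem:nonchar}. Since $q\notin\C a$, the hyperplane $\{\ip{\zeta-q}{a}=0\}$ meets $\B$. Use a projective map to identify $\overline\B$ with the closed Siegel domain
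\[
\{(w,y)\in\C^{n-1}\times\C:\re y\ge|w|^2\}\cup\{\infty\},
\]
so that $q$ is the origin and this hyperplane is $\{w_1=0\}$. After a rotation of $w_1$, the function $\ip{\zeta-q}{a}$ is a positive multiple of $w_1/\lambda$, where $\lambda$ is affine and $\lambda(0)=1$. Hence there is a constant $c_0$ such that a point of the closed Siegel domain satisfies
\begin{equation}\label{eq:inside}
(w,y)\in\widehat C\qquad\text{whenever}\qquad \re w_1>c_0|w_1|(|w|+|y|).
\end{equation}

Let $\delta_s(w,y)=(sw,s^2y)$ for $s>0$, and put $x_s=\delta_s(e_1,1)\in S$. By \eqref{eq:inside}, a fixed neighborhood of $x_1$ in $S$ is mapped into $C$ by $\delta_s$ for all small $s$.

\begin{lemma}\label{lem:rec}
There are a CR immersion $\kappa$, a neighborhood $N$ of $x_1$ in $S$, numbers $\varepsilon_k\to0$ and a convergent sequence $\tau_k$ in $G$ such that $f\circ\delta_{\varepsilon_k}=\kappa\circ\tau_k$ on $N$.
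\end{lemma}

\begin{proof}
By compactness, $f(x_s)$ has an accumulation point $\kappa(p)$ as $s\to0$. Here $\kappa$ is an injective CR immersion of a cap $V$ with center $p$ and small radius $4\varrho$. Let $V'$ be the closed concentric cap of radius $3\varrho$.

The path $f(x_s)$ cannot stay in $\kappa(V')$ for all small $s$. Otherwise $\kappa^{-1}\circ f$ would agree with a single $\tau\in G$ near that part of the path. Then $\tau q\in V'$, and $\kappa\circ\tau$ would extend $f$ across $q$.

So there are $s_k'>\varepsilon_k>s_k''$, all tending to zero, with two properties. First, $f(x_s)\in\kappa(V')$ for $s_k''\le s\le s_k'$. Second, the points $\kappa^{-1}f(x_s)$ for $s=s_k',\varepsilon_k,s_k''$ are at distances $\varrho,2\varrho,3\varrho$ from $p$. Choose $\tau_k\in G$ such that $f\circ\delta_{\varepsilon_k}=\kappa\circ\tau_k$ near the arc $\{x_s:s_k''/\varepsilon_k\le s\le s_k'/\varepsilon_k\}$. After passing to a subsequence, the images under $\tau_k$ of
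\begin{equation}\label{eq:three}
x_{s_k'/\varepsilon_k},\qquad x_1,\qquad x_{s_k''/\varepsilon_k}
\end{equation}
converge to three distinct points of $V'$.

Suppose that $(\tau_k)$ has no convergent subsequence. By the Cartan decomposition of $G$, after passing to a subsequence there are $b,b'\in S$ such that $\tau_k^{-1}\to b'$ locally uniformly on $S\setminus\{b\}$. At least two of our three limit points differ from $b$, and the corresponding sequences in \eqref{eq:three} converge to $b'$. Since $s_k''/\varepsilon_k<1<s_k'/\varepsilon_k$, this forces $b'=x_1$.

Let $p^*\neq b$ be one of the three limit points. Let $C'$ be any cap that contains $p^*$ and is relatively compact in $S\setminus\{b\}$. For large $k$, the set $\tau_k^{-1}C'$ is close to $x_1$, so $f\circ\delta_{\varepsilon_k}\circ\tau_k^{-1}$ is defined on $C'$. It agrees with $\kappa$ near a point close to $p^*$, and hence on $C'\cap V$. As $C'$ exhausts $S\setminus\{b\}$, these maps fit together to a CR immersion of $S\setminus\{b\}$. This contradicts our assumption.

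So a subsequence of $(\tau_k)$ converges. Choose a connected neighborhood $N$ of $x_1$ such that $\tau_kN\subset V$ and $\delta_{\varepsilon_k}N\subset C$ for large $k$. The identity $f\circ\delta_{\varepsilon_k}=\kappa\circ\tau_k$ then holds on $N$.
\end{proof}

\begin{lemma}\label{lem:hyp}
Let $H=\{w_1=c+dy\}$, where $0<|c|\le2\re c$ and $d$ is a sufficiently large real number, independent of $c$. Then $H\cap\overline\B\subset\widehat C$. This set shrinks to $q$ as $c\to0$ and $d\to\infty$.
\end{lemma}

\begin{proof}
The projective closure of $H$ does not contain $\infty$. On $H\cap\overline\B$ we have
\[
\re w_1\ge\tfrac12|c|+d|w|^2 .
\]
Hence $|w|\le1/d$ and $|y|\le(|w|+|c|)/d$, which proves the last assertion. For $d\ge1$ we also get $|w_1|(|w|+|y|)\le2|w|^2+|c|/d^2$. So \eqref{eq:inside} applies once $d>2c_0$ and $d^2>2c_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cross}]
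By Lemma \ref{lem:entire}, we may keep the assumption and notation above. For each $k$, choose $l>k$ such that $\vartheta=\varepsilon_l/\varepsilon_k\le1/k$, and put $h=\tau_k^{-1}\tau_l$. All limits below are taken as $k\to\infty$, so that $\vartheta\to0$ and $h\to I$.

Fix $s_0>0$ such that the arc $x(s)=(e_1,1+is)$, $|s|\le s_0$, lies in $N$. For large $k$, Lemma \ref{lem:rec} gives
\[
f\circ\delta_{\varepsilon_l}=\kappa\circ\tau_k\circ h=f\circ\delta_{\varepsilon_k}\circ h
\]
near this arc. So the points
\[
\zeta_0=\delta_{\varepsilon_l}x(s),\qquad\zeta_1=\delta_{\varepsilon_k}h\,x(s)
\]
have the same image under $f$. They are distinct, and their transition is $\gamma=\delta_{\varepsilon_k}h\,\delta_{\varepsilon_l}^{-1}$.

Write $h\,x(s)=(w^*,y^*)$. Both points lie on $H=\{w_1=c+dy\}$, where
\[
\varepsilon_kd=\frac{w_1^*-\vartheta}{y^*-\vartheta^2(1+is)}\longrightarrow\frac1{1+is},
\qquad
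\frac{c}{\varepsilon_l}=1-\vartheta\,\varepsilon_kd\,(1+is)\longrightarrow1 ,
\]
uniformly for $|s|\le s_0$. For large $k$, the imaginary part of $d$ has opposite signs at $s=\pm s_0$. Choose $s$ so that $d$ is real. Then $d\to+\infty$, $c\to0$ and $0<|c|\le2\re c$. By Lemma \ref{lem:hyp}, $H\cap\overline\B\subset\widehat C$, and $H$ misses the center of the ball.

In the homogeneous coordinates $(1,w,y)$, the matrix of $\delta_s$ is $\diag(s^{-1},1,\dots,1,s)$. Hence $|\tr\gamma|=|\tr(h\,\delta_{1/\vartheta})|\to\infty$. For large $k$, therefore, $\gamma$ has an eigenvalue $\mu$ with $|\mu|>1$, so it is loxodromic. Its other eigenvalues are $1/\bar\mu$ and $n-1\ge1$ numbers of modulus one. Thus $\gamma$ is not quadratic, and $(H,\zeta_0,\zeta_1)$ is a crossing.
\end{proof}

\section{Finite ball quotients}\label{sec:finite}

The next lemma is standard; compare \cite{Hu}.

\begin{lemma}\label{lem:quot}
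If there is a CR immersion $f:S\to\partial\Omega$, then $\Omega$ is biholomorphic to $\B/\Gamma$ for a finite group $\Gamma\subset U(n)$ acting freely on $S$.
\end{lemma}

\begin{proof}
The map $f$ is the universal covering of a component of $\partial\Omega$. Its deck group is a finite subgroup $\Gamma\subset G$ acting freely on $S$. After conjugation, $\Gamma\subset U(n)$. The extension $f:\B\to\Omega$ of Lemma \ref{lem:fill} is $\Gamma$-invariant and proper. Since $\Omega$ is irreducible, it induces a finite surjection $\B/\Gamma\to\Omega$. This map is one-to-one over points near $f(S)$, so it has degree one. As $\Omega$ is normal, it is a biholomorphism.
\end{proof}

For the Einstein condition, the following is the main result of \cite{GSa}. We include the proof, which is theirs once Lemma \ref{lem:box} is available.

\begin{proposition}\label{prop:finite}
Let $\Gamma\subset U(n)$ be finite and act freely on $S$. If the Bergman metric of $\B/\Gamma$ has constant scalar curvature, then $\Gamma$ is trivial.
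\end{proposition}

\begin{proof}
The space $A^2(\B/\Gamma)$ consists of the $\Gamma$-invariant forms on $\B$, with squared norm divided by $|\Gamma|$. By \eqref{eq:pull}, its kernel is the rational function $K=\sum_{\gamma\in\Gamma}\ell_\gamma^{-(n+1)}$.

Suppose that $A\in\Gamma$ is not scalar. Since $1$ is not an eigenvalue of $A$, the matrix $\diag(1,A)$ has at least three distinct eigenvalues, so $A$ is not quadratic. If $\zeta\neq0$ is not an eigenvector of $A$, we can solve $\zeta\cdot\xi=(A\zeta)\cdot\xi=1$. Proposition \ref{prop:local}, with $O=\C^n\times\C^n$, gives a contradiction.

So $\Gamma$ consists of the scalar $m$-th roots of unity for some $m$. Then $K=F(x)$, where
\[
x=\zeta\cdot\xi,\qquad F(x)=\sum_{\mu^m=1}\frac{\mu^n}{(1-\mu x)^{n+1}} .
\]
Lemma \ref{lem:box}, applied at $x=1$, gives $\det g=(n+1)^nK$. Explicitly,
\begin{equation}\label{eq:ode}
(F'/F)^{n-1}\,(xF'/F)'=(n+1)^nF .
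\end{equation}
At a zero of $F$ in $\C\setminus\{0\}$, the left side would have a pole. So there is no such zero.

On the other hand, $F$ has $m(n+1)$ poles, counted with multiplicity. Expanding in powers of $x$ and of $1/x$ shows that $F$ vanishes to order at most $m-1$ at $0$, and to order $n+m$ at $\infty$. So it has at least $(n-1)(m-1)$ other zeros. Hence $m=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sph} and \ref{thm:main}]
Assume the hypotheses of Theorem \ref{thm:sph}, and apply Proposition \ref{prop:cross} to a component of $\partial\Omega$. Proposition \ref{prop:nocross} excludes crossings, so there is a CR immersion $S\to\partial\Omega$. Lemma \ref{lem:quot} and Proposition \ref{prop:finite} show that $\Omega$ is biholomorphic to $\B$. This proves Theorem \ref{thm:sph}.

If the Bergman metric is K\"ahler-Einstein, then $\partial\Omega$ is spherical by \cite[Theorem 1.1]{HL}, and Theorem \ref{thm:sph} applies. Conversely, the Bergman metric of $\B$ is K\"ahler-Einstein. This proves Theorem \ref{thm:main}.
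\end{proof}

\section{Extremal Bergman metrics}\label{sec:ext}

Theorem \ref{thm:ext} follows from Theorem \ref{thm:sph} and the next proposition. Its proof combines arguments given for domains by Fu-Wong \cite{FW}, Huang-Li \cite{HL2} and Ebenfelt-Ganguly \cite{EG}.

\begin{proposition}
If the Bergman metric of $\Omega$ is extremal, then it has constant scalar curvature and $\partial\Omega$ is spherical.
\end{proposition}

\begin{proof}
Work in coordinates near a point of $\partial\Omega$. By \cite[Proposition 3.1]{HL}, the kernel $K$ on the diagonal differs, by a function smooth up to the boundary, from the kernel of a strongly pseudoconvex domain in $\C^n$ with the same local boundary. Let $r>0$ be a Fefferman defining function \cite{Fe2}, so that
\[
\det(-\partial\db\log r)=r^{-(n+1)}\big(1+O(r^{n+1})\big).
\]
Fefferman's expansion \cite{Fe} gives $K=\phi\,r^{-(n+1)}+\psi\log r$, with $\phi$ and $\psi$ smooth up to the boundary. We use two known facts about these coefficients.
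\begin{enumerate}
\item If $n\ge3$, then $\phi=1+br^2+O(r^3)$. The boundary is spherical wherever $b$ vanishes on an open piece of it. This is due to Christoffers \cite{Chr} and Chern-Moser \cite{CM}; see \cite[Proposition 2.1]{HX}.
\item If $n=2$, then $\phi=1+O(r^3)$. The boundary is spherical wherever $\psi$ vanishes to infinite order on an open piece of it. This is due to Graham and Burns \cite{Gr}.
\end{enumerate}

It follows from the formula for $K$ that $v=\log(r^{n+1}K)$, $u$ and $\Delta u$ have asymptotic expansions in the terms $r^k(\log r)^j$, which may be differentiated termwise; compare \cite{En}. The \emph{leading term} of such an expansion has the least $k$, and then the greatest $j$, whose coefficient is not identically zero.

Let $g_0=-(n+1)\partial\db\log r$. Choose $(1,0)$ vector fields $L_1,\dots,L_{n-1}$ that annihilate $r$ and are orthonormal for $-\partial\db r$, and choose $L_n$ with $L_nr=1$. In the frame $r^{1/2}L_1,\dots,r^{1/2}L_{n-1},rL_n$, we have $g_0=(n+1)I+o(1)$. If $w$ has leading term $w_0r^k(\log r)^j$ with $k\ge1$, then in this frame
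\[
\partial\db w=r^k(\log r)^j\big(w_0\diag(-k,\dots,-k,k(k-1))+o(1)\big).
\]
In particular $g=g_0+\partial\db v=(n+1)I+o(1)$, and
\begin{equation}\label{eq:ind2}
\Delta w=r^k(\log r)^j\Big(\frac{k(k-n)}{n+1}\,w_0+o(1)\Big).
\end{equation}
Since $u=\log\det(I+g_0^{-1}\partial\db v)-v+O(r^{n+1})$, we obtain
\[
u=-\frac{3(n-1)}{n+1}\,br^2+o(r^2)\quad\text{if }n\ge3,\qquad u=O(r^3\log r)\quad\text{if }n=2.
\]

In both cases $\Scal+n=-\Delta u=O(r^2)$. The differential of this function is $O(r)$, and $g^{-1}$ is bounded in coordinates. So the holomorphic vector field $\nabla^{1,0}\Scal$ tends to zero on an open piece of the boundary, and therefore vanishes identically. Hence $\Scal\equiv-n$ and $\Delta u=0$.

If $n\ge3$, then \eqref{eq:ind2} with $k=2$ gives $b=0$ on the boundary, which is therefore spherical.

If $n=2$, a leading term of $u$ would have $k\ge3$, which \eqref{eq:ind2} excludes. So $u$ vanishes to infinite order, and so does
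\[
K^3\det g-9K^4=9K^4(e^u-1).
\]
Now $K^3\det g$ is the determinant of the $3\times3$ matrix with entries $K$, $K_i$, $K_{\bar j}$, $K_{i\bar j}$. It is therefore a polynomial of degree at most three in $\log r$, whose coefficients are smooth up to powers of $r$. The coefficient of $(\log r)^4$ on the left side is thus $-9\psi^4$. Hence $\psi$ vanishes to infinite order, and the boundary is spherical.
\end{proof}

\end{document}
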